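\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\term}[1]{\textbf{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LEG}{\mathrm{LEG}}
\newcommand{\IN}{\mathrm{IN}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\rise}{\mathrm{rise}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rd}[1]{\lfloor #1\rfloor_2}

\title{Near-Optimal Approximation for Tollbooth Pricing on a Cactus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the tollbooth problem a vendor prices the $m$ edges of a network, and every buyer purchases a cheapest path between her two vertices if it fits her budget. The goal is to maximize revenue. The best known approximation ratio is $O(\log m/\log\log m)$, due to Gamzu and Segev for trees and to Turko and Byrka for cactus graphs.

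We give a deterministic polynomial time $O(\log m/(\log\log m)^2)$-approximation for cactus graphs. The ratio is new already for trees. We also prove that little room remains. On trees, no constant ratio is possible unless $\mathrm{P}=\mathrm{NP}$, and no ratio $o(\log m/(\log\log m)^3)$ is possible unless 3SAT has subexponential algorithms. If the Projection Games Conjecture is assumed as well, our ratio is optimal up to a constant factor.
\end{abstract}

\section{Introduction}

The owner of a road network sets a toll on every road. Each driver wants to travel between two cities and has a budget. She takes a cheapest route if she can afford it and stays at home otherwise. The tollbooth problem asks for tolls that bring the largest revenue. It is a case of envy-free pricing with unlimited supply, and it was introduced for trees by Guruswami et al.~\cite{Guruswami}. Turko and Byrka~\cite{TB} extended it to cactus graphs, where no edge lies on two simple cycles and a driver may have many routes.

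For both classes, the known upper bound on the approximation ratio is nearly logarithmic, while the known lower bound is a constant. This work improves both bounds and brings them within a factor of $\log\log m$ of each other.

\subsection{Related work}

With $m$ goods and $n$ buyers, a single common price gives an $O(\log m+\log n)$-approximation~\cite{Guruswami}, even for arbitrary valuations~\cite{BBM}. For buyers who each want one fixed set of goods, Demaine et al.~\cite{Demaine} proved polylogarithmic hardness.

On trees, Elbassioni et al.~\cite{ERRS} obtained the ratio $O(\log m)$, and Gamzu and Segev~\cite{GS} improved it to $O(\log m/\log\log m)$. Turko and Byrka~\cite{TB} reached the same ratio on cactus graphs. These are the best earlier guarantees we know of; see also the recent account in~\cite{Hoefer}. The problem on trees is APX-hard~\cite{Guruswami}, and we know of no earlier superconstant lower bound.

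More is known in special cases. On paths (the highway problem), Grandoni and Rothvo\ss~\cite{GR} gave a PTAS. For trees with all budgets within a constant factor of each other, Cygan et al.~\cite{Cygan} obtained the ratio $O(\log\log m)$. Beyond cactus graphs, Constantinescu, Turko and Wattenhofer~\cite{CTW} gave an $O(\log m)$-approximation for grids of bounded width.

\subsection{Our results}

\begin{theorem}\label{thm:main}
The tollbooth problem on cactus graphs with $m$ edges has a deterministic polynomial time approximation algorithm with ratio $O\bigl(\log m/(\log\log m)^2\bigr)$.
\end{theorem}

Our lower bounds hold already for trees. The Projection Games Conjecture is stated in Section~\ref{sec:hard}.

\begin{theorem}\label{thm:hard}
Consider polynomial time algorithms for the tollbooth problem on trees with $m$ edges.
\begin{enumerate}
\item Unless $\mathrm{P}=\mathrm{NP}$, none of them has a constant approximation ratio.
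\item Suppose that, for some $\varepsilon>0$, 3SAT instances of size $N$ cannot be decided in time $2^{O(N^\varepsilon)}$. Then none of them has ratio $o\bigl(\log m/(\log\log m)^3\bigr)$.
\item If, in addition, the Projection Games Conjecture holds, then none of them has ratio $o\bigl(\log m/(\log\log m)^2\bigr)$.
\end{enumerate}
\end{theorem}

The assumption in item~2 follows from the Exponential Time Hypothesis. Under the assumptions of item~3, the best ratio is $\Theta(\log m/(\log\log m)^2)$, both for trees and for cactus graphs.

\subsection{Model and preliminaries}

An instance consists of a connected simple cactus $G$ with $m$ edges and a list of $n$ buyers. Buyer $i$ has distinct vertices $u_i,v_i$ and a budget $b_i>0$. As in~\cite{GS,TB}, identical buyers are listed separately. Given nonnegative edge prices, let $d_i$ be the cost of a cheapest $u_i$-$v_i$ path. Buyer $i$ is \term{served} if $d_i\le b_i$, and then she pays $d_i$. The largest possible total payment is $\OPT$.

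Logarithms are binary. For a positive integer $x$, we write $\rd{x}$ for the largest power of two not exceeding $x$, and we put $\rd{0}=0$. We assume that $m$ is large, since for bounded $m$ the algorithm of~\cite{TB} has a constant ratio. Budgets may be exceeded by a constant factor, for the following reason.

\begin{remark}\label{rem:scale}
If the buyers with $d_i\le cb_i$ have total cost $V$, then dividing all prices by $c$ yields revenue at least $V/c$.
\end{remark}

\subsection{Overview of techniques}

The algorithms of~\cite{GS,TB} divide the buyers among $K=\Theta(\log m/\log\log m)$ levels and collect revenue from one level. We collect revenue from many levels at once.

\textbf{Removing the choice of routes:}
At a constant loss, we replace the cactus by a tree of linear pieces called strands. The tree of biconnected components, and the idea of leaving one edge of each cycle unused, come from~\cite{TB}. We combine them with heavy paths~\cite{ST}. The strands are grouped into parts, which form a tree of depth less than $K$. A buyer's path then consists of a section in its topmost part and two descending legs.

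\textbf{Revenue from the legs:}
It is standard to make one side of a path free at random and optimize the other~\cite{BB,GS}. Selecting one level does this with probability about $1/K$. We instead toss a coin for every part, and make everything below a run of about $\log K$ heads free. One run serves $\Theta(\log K)$ levels, and this is where we gain a factor of $\log\log m$.

\textbf{Revenue from the topmost part:}
Here we obtain the ratio $(\log m)^{1-\Omega(1)}$. We enumerate rounded distance profiles around a vertex, as in~\cite{ESZ}, and use the highway algorithm on long paths, as in~\cite{Cygan}. The profiles are combined by a linear program over the states of a dynamic program~\cite{MRC}, which is sampled from the root down (compare~\cite{GTW}). The new step concerns a leg that is unlikely to be cheap in this sample. We show that it can be made free with little damage to other buyers.

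\textbf{Hardness:}
We place a copy of a Label Cover instance at every internal vertex of a tree. Such recursion was used for Group Steiner Tree by Halperin and Krauthgamer~\cite{HK}, and together with the Projection Games Conjecture in~\cite{GLL}. Labels are represented by geometrically growing budgets, a common device in pricing reductions~\cite{Demaine}. A potential argument shows that, without a good labeling, only $O(\log K)$ levels' worth of revenue can be collected. This is the same factor that the runs of heads achieve.

\section{Graph decomposition}

\subsection{The tree of strands}

\begin{definition}
A \term{strand instance} is a rooted tree whose nodes are called \term{strands}. A strand $Q$ has positions $0,1,\dots,t_Q$ and is either \term{open} or \term{closed}. Every strand other than the root is attached to a position of its parent. Every endpoint of a buyer is located at a position of some strand.

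For an endpoint $u$, define $\pos_Q(u)$ as follows. If $u$ is located in $Q$, it is the position of $u$. If $u$ is located in the subtree of a child of $Q$, it is the position to which that child is attached. Otherwise it is $0$.

A \term{solution} $h$ gives every strand a \term{break} $\beta_Q\in\{0,\dots,t_Q\}$ and \term{heights}
\[
0=h_Q(0)\le h_Q(1)\le\dots\le h_Q(\beta_Q),\qquad h_Q(x)=0\ \text{ for }x>\beta_Q .
\]
Open strands must have $\beta_Q=t_Q$. The cost for buyer $i$ is
\begin{equation}\label{eq:cost}
c_i(h)=\sum_Q\bigl|h_Q(\pos_Q(u_i))-h_Q(\pos_Q(v_i))\bigr| .
\end{equation}
She is served, and pays $c_i(h)$, if this is within her budget.
\end{definition}

An open strand models a path. A closed strand models a cycle in which the edge after the break is not needed. To \term{zero} a strand means to set all its heights to $0$. This never increases a cost.

\begin{lemma}\label{lem:strands}
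In polynomial time one can construct a list of strand instances with the following properties. Each has at most $n$ buyers, $O(m)$ strands and positions, and integer budgets bounded by a polynomial in $m$ and $n$.
\begin{enumerate}
\item After one common rescaling of the budgets of $G$, a solution of revenue $V$ to any of them yields prices on $G$ of revenue at least $V/4$.
\item One of them has a solution of revenue $\Omega(\OPT)$ whose heights are integers not exceeding $H=m(4mn+2)$.
\item Strands have integer sizes $|Q|\in[1,m]$. The sizes of the children of $Q$ sum to at most $|Q|$, and a strand three generations below $Q$ has size at most $|Q|/2$.
\end{enumerate}
\end{lemma}

The main point is that the metric of a cycle can be replaced by one of $18$ simple functions, so that each given distance survives with constant probability. The proof is in Appendix~\ref{app:strands}.

We run the rest of the algorithm on every instance in the list and keep the best result. For the analysis, fix the instance from item~2, let $b_i$ denote its budgets, and let $h^*$ be the solution from that item.

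\subsection{Balanced decomposition}

Put
\[
k=\lceil(\log m)^{1/50}\rceil,\qquad K=\lfloor\log_k m\rfloor+2,\qquad J=\lceil\log(mn)\rceil .
\]
A \term{part} is a maximal connected set of strands with the same value of $\lfloor\log_k|Q|\rfloor$. The parts form a rooted tree, and every path descending from its root has at most $K-1$ parts.

Sizes within a part differ by a factor smaller than $k$. By item~3 of Lemma~\ref{lem:strands}, a part thus has at most $3\lceil\log k\rceil$ generations, with at most $k$ strands in each. It therefore has at most $k'=3k\lceil\log k\rceil$ strands.

\begin{remark}\label{rem:history}
A polynomially bounded integer $x$ has $O(J)$ possible values of $\rd{x}$. Since $K=O(\log m/\log\log m)=O(J/\log J)$, there are only $2^{O(J)}$ vectors of at most $K$ such values. This is polynomial in $m$ and $n$.
\end{remark}

\subsection{Splitting the revenue into two subproblems}

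The \term{top part} $P_i$ of buyer $i$ is the lowest common ancestor of the parts containing her endpoints. Her two \term{legs} are the paths of parts that lead from just below $P_i$ to these endpoints. A leg may be empty.

Only strands in $P_i$ and on the legs contribute to~\eqref{eq:cost}. We call the contribution of $P_i$ the \term{inner cost}. A part $P$ on the leg to an endpoint $u$ contributes
\[
\lambda_P(u)=\sum_{Q\in P}h_Q(\pos_Q(u)).
\]
Let $\IN$ and $\LEG$ be the total inner cost and the total leg cost of the buyers served by $h^*$. Then $\IN+\LEG=\Omega(\OPT)$. Section~\ref{sec:legs} approximates $\LEG$, and Section~\ref{sec:inner} approximates $\IN$.

\section{Leg costs}\label{sec:legs}

\subsection{The one-sided case}

Let $\mathcal Z$ be a set of parts whose strands have to be zeroed. A leg of buyer $i$ is \term{eligible} if $P_i$ and all parts of her other leg belong to $\mathcal Z$. Her whole cost is then incurred on the eligible leg. Let $V(\mathcal Z)$ be the sum of $\lambda_P(u)$ under $h^*$, taken over the eligible legs of buyers served by $h^*$ and over the parts $P\notin\mathcal Z$ on these legs.

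\begin{lemma}\label{lem:oneside}
Given $\mathcal Z$, a solution of revenue at least $V(\mathcal Z)/4$ can be found in polynomial time.
\end{lemma}

\begin{proof}
Consider solutions with heights in $\{0,\dots,H\}$ that vanish on $\mathcal Z$. The rounded cost of a leg is $\sum_P\rd{\lambda_P(u)}$, which lies between half its cost and its cost. We maximize the sum of the rounded costs of those eligible legs whose rounded cost is within the budget. Zeroing $\mathcal Z$ in $h^*$ shows that the maximum is at least $V(\mathcal Z)/2$. Remark~\ref{rem:scale} with $c=2$ then gives the claim.

The maximum is found by dynamic programming over positions. The state at a position describes the path leading to it from the root. It consists of:
\begin{itemize}
\item the rounded contribution of each part already left;
\item the exact contribution of the strands already left in the current part;
\item the current height, and whether the break has been passed.
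\end{itemize}
The state at an endpoint determines the rounded cost of each leg ending there. Given the state at a position, the rest of its strand and the subtrees attached there are independent subproblems. By Remark~\ref{rem:history}, the number of states is polynomial.
\end{proof}

\subsection{The leg subproblem}

Let $\nu=\lceil\log(2K)\rceil$. Add a path of $\nu$ auxiliary nodes above the root part, and toss a fair coin for every part and every auxiliary node. A \term{run} is a descending path of $\nu$ nodes that all show heads. Put a part into $\mathcal Z$ if it shows heads or lies below a part at which a run ends.

\begin{lemma}\label{lem:runs}
Let $P$ be a part on a leg $\Lambda$ of buyer $i$. With probability at least $(\nu-1)2^{-\nu-4}$, the leg $\Lambda$ is eligible and $P\notin\mathcal Z$.
\end{lemma}

\begin{proof}
For $1\le j\le\nu-1$, let $\mathcal E_j$ be the event that all of the following hold:
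\begin{itemize}
\item $P_i$ and its $j-1$ nearest ancestors show heads, and the next ancestor shows tails;
\item the first $\nu-j$ parts of the other leg show heads (all of them, if it has fewer);
\item the first part of $\Lambda$ and the part $P$ show tails.
\end{itemize}
These events are disjoint, and each has probability at least $2^{-\nu-3}$. Under $\mathcal E_j$, the other leg either shows only heads or completes a run. In both cases $\Lambda$ is eligible.

Under $\mathcal E_j$, the part $P$ belongs to $\mathcal Z$ only if a run ends at one of the parts above it. On the path from the root to $P$, the $j<\nu$ heads fixed by $\mathcal E_j$ have tails on both sides. Such a run must therefore consist of coins that $\mathcal E_j$ does not fix. Its conditional probability is at most $K2^{-\nu}\le1/2$.
\end{proof}

The event in Lemma~\ref{lem:runs} depends on $O(K)=O(\log m)$ coins. Naor and Naor~\cite{NN} construct, in time polynomial in $M$, $2^t$ and $1/\gamma$, a sample space of $M$ bits in which any $t$ bits are within statistical distance $\gamma$ of uniform. With $\gamma=2^{-\nu-5}$, the probability in the lemma remains $\Omega(\log K/K)$. Hence $\E[V(\mathcal Z)]=\Omega(\log K/K)\cdot\LEG$ over this space. We apply Lemma~\ref{lem:oneside} to each of its points.

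\begin{lemma}\label{lem:legs}
A solution of revenue $\Omega\bigl((\log\log m)^2/\log m\bigr)\cdot\LEG$ can be found deterministically in polynomial time.
\end{lemma}

\section{Inner costs}\label{sec:inner}

\subsection{Flattening the parts}

Number the strands of each part. For $j\le k'$, keep the $j$-th strand of every part and zero all the others. If a part has fewer than $j$ strands, it keeps a dummy strand with the single position $0$.

The result is again a strand instance, which we call \term{flat}. Its tree is the tree of parts. The endpoints and child parts of a part are placed on its kept strand $Q$ according to $\pos_Q$. A kept strand inherits the size of the topmost strand of its part, so the sizes of its children still sum to at most its own size.

In a flat instance, buyer $i$ has a \term{top strand}, on which her endpoints have positions $x_i\le x_i'$. Her inner cost is $\pi_i(h)=|h(x_i')-h(x_i)|$, where we omit the name of the strand. For some $j$, the buyers served by the restriction of $h^*$ have total inner cost at least $\IN/k'$. The algorithm tries every $j$. For the analysis we fix a good one and denote the restriction by $h^*$ again.

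Let $D=\lceil(\log m)^{1/25}\rceil$. A child of $Q$ is \term{large} if its size is at least $2^{-D}|Q|$. A buyer is \term{near} if one of her legs starts with a large child of her top strand, and \term{far} otherwise. Let $\IN_{\rm near}$ and $\IN_{\rm far}$ be the total inner costs of the near and far buyers served by $h^*$.

\subsection{Far buyers}

\begin{lemma}\label{lem:far}
A solution of revenue $\Omega(D/\log m)\cdot\IN_{\rm far}$ can be found in polynomial time.
\end{lemma}

\begin{proof}
Consider a strand $Q$, the far buyers whose top strand is $Q$, and their inner costs only. Fix a break $\beta$ and move all positions beyond $\beta$ to $0$. What remains is a tollbooth instance on a path. The deterministic PTAS of~\cite{GR} solves it within a factor of $2$, and we take the best permitted $\beta$.

Group the strands by $\lfloor(\log|Q|)/D\rfloor$. There are $O(\log m/D)$ groups. The legs of a far buyer avoid the group of her top strand. So if we use the computed heights in one group and zero all other strands, every far buyer of that group faces only her inner cost. The best group gives the claim.
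\end{proof}

\subsection{Pricing strategies for near buyers}\label{sec:strategies}

We next restrict the solutions so that they are assembled from short lists of local choices.

At most $2^D$ positions of a strand carry a large child. Arrange them in a binary search tree with at most $D+1$ levels. Each node of this tree has a \term{pivot} $\mu$ and an interval of positions. The root has all positions, and the two children of a node have the positions of its interval before and after its pivot. A near buyer belongs to the highest node whose pivot lies in $[x_i,x_i']$. Such a node exists, because $x_i$ or $x_i'$ carries a large child, and its interval contains $[x_i,x_i']$.

Suppose that a near buyer has positive inner cost under $h^*$, and let $\beta$ be the break of her top strand. She is of at least one of three \term{kinds}:
\begin{itemize}
\item[(a)] $x_i\le\beta<x_i'$, so that $\pi_i(h^*)=h^*(x_i)$;
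\item[(b)] $x_i'\le\beta$ and $h^*(x_i')-h^*(\mu)\ge\pi_i(h^*)/2$;
\item[(c)] $x_i'\le\beta$ and $h^*(\mu)-h^*(x_i)\ge\pi_i(h^*)/2$.
\end{itemize}

\begin{definition}
Let $g=\lceil\log K\rceil$. A \term{scheme} consists of a kind, a level of the search trees, and a number $\gamma\in\{0,\dots,g-1\}$. Its \term{scales} are $\sigma_0=0$ and $\sigma_s=2^{\gamma+g(s-1)}$ for $1\le s\le S$, where $S$ is the least index with $\sigma_S\ge H$.

A scheme divides every strand into intervals called \term{cells}. For kind (a), the whole strand is one cell with pivot $0$, and it holds all near buyers with this top strand. For kinds (b) and (c), the cells are the intervals at the chosen level, with their pivots and buyers. Each remaining position is a cell without buyers and is its own pivot.
\end{definition}

There are $O(Dg)$ schemes, and $S=O(J/g)$. Fix a scheme and a cell $I=\{l,\dots,l'\}$ with pivot $\mu$. Let $\beta$ be either $\infty$, meaning that $I$ contains no break, or a position of $I$. The latter is permitted only on closed strands.

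The \term{track} is the sequence $\mu+1,\dots,\min(l',\beta)$ for kinds (a) and (b), and the sequence $\mu-1,\mu-2,\dots,l$ for kind (c). It is empty if $\beta<\mu$. A buyer of the cell is \term{compatible} if $x_i\le\beta<x_i'$ for kind (a), and if $x_i'\le\beta$ for the other kinds. Her \term{tip} is $x_i'$ for kind (b) and $x_i$ otherwise.

A \term{staircase} is a map $f$ from the track to $\{0,\dots,S\}$ that is nondecreasing along the track. Its weight is $\sum_xw(x,f(x))$, where
\[
w(x,s)=\sigma_s\cdot\bigl|\{\text{compatible buyers }i\text{ with tip }x\text{ and }\sigma_s\le2b_i\}\bigr| .
\]
Let $\omega$ be the largest weight of a staircase. There may be too many staircases to list, but a small family approximates all of them.

\begin{lemma}\label{lem:stairs}
One can compute in polynomial time a family $\mathcal F$ of $2^{O(J)}$ staircases with the following property. For every staircase $f$ there are $f^-,f^+\in\mathcal F$ such that $f^-\le f\le f^+$ and, for both $f'=f^-$ and $f'=f^+$,
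\[
\sum_{x:\,f'(x)\ne f(x)}w(x,f(x))\le\omega/K .
\]
\end{lemma}

The proof is in Appendix~\ref{app:stairs}.

\begin{definition}
An \term{action} in the cell $I$ consists of $\beta$ and a function $\rise$ on the positions of $I$ up to $\beta$. The zero function is always permitted. If the track is nonempty, each $f\in\mathcal F$ gives further functions:
\begin{itemize}
\item For kinds (a) and (b), $\rise$ is $0$ up to $\mu$ and equals $\sigma_{f(x)}$ on the track.
\item For kind (c) and each integer $0\le F\le\sigma_{f(l)}$, $\rise$ equals $\max(F-\sigma_{f(x)},0)$ on the track and equals $F$ from $\mu$ on.
\end{itemize}
A \term{structured solution} selects one action in each cell. The \term{offset} of a cell is the height of the last position of the preceding cell, or $0$ for the first cell of a strand. A position $x$ has height equal to the offset plus $\rise(x)$, except that all positions after the first break of a strand have height $0$.

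The \term{value} of a structured solution is the sum of $\pi_i$ over those buyers of the cells for whom $\pi_i\le2b_i$ and each leg costs at most $b_i$.
\end{definition}

Every function $\rise$ is nondecreasing and vanishes at $l$, so structured solutions are indeed solutions. Each cell has polynomially many actions.

\begin{lemma}\label{lem:structured}
Some scheme has a structured solution of value $\Omega(\IN_{\rm near}/(Dg))$.
\end{lemma}

We round $h^*$ so that no height increases, which keeps all legs affordable. If the error from Lemma~\ref{lem:stairs} is too large, then a single depth of the tree already gives enough value. The details are in Appendix~\ref{app:structured}.

\subsection{Constructing a global price assignment}

\begin{lemma}\label{lem:global}
Given a scheme, one can find deterministically in polynomial time a solution whose revenue is $\Omega(K^{-10/11})$ times the largest value of a structured solution.
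\end{lemma}

The rest of this subsection proves the lemma. For each endpoint, attach at its location a new leaf strand with a single position and a single cell, and move the endpoint there. Every leg is now a nonempty path $Z_1,\dots,Z_t$ ending in a leaf, and all depths lie in $\{0,\dots,K-1\}$.

The cells form a tree. The predecessor of a cell is the preceding cell of its strand. For the first cell of a strand, it is the cell to which the strand is attached.

\subsubsection{The linear program}

The \term{history} $\eta_Z$ of a strand $Z$ lists, for each proper ancestor $Q$, the number $\rd{h_Q(x)}$, where $x$ is the position at which the path to $Z$ leaves $Q$. For $Z$ in the subtree of $Y$, let $\ell(Y,Z)$ be the sum of the entries of $\eta_Z$ that belong to $Y$ and its descendants. The cost of a leg lies between $\ell(Z_1,Z_t)$ and $2\ell(Z_1,Z_t)$.

The \term{state} of a cell is the history of its strand, together with its offset or a mark that the break has been passed. A \term{move} $\alpha$ of a cell is a pair of a state and an action. By Remark~\ref{rem:history}, there are polynomially many moves. A move determines the states of all successor cells, and the inner cost $\pi_i(\alpha)$ of each buyer of the cell.

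We use a variable $y(\alpha)\ge0$ for each move and impose flow conservation. For each cell and state, the sum of $y$ over the moves with this state equals the sum of $y$ over the predecessor's moves that induce it. At the root cell, this sum is $1$ for the initial state and $0$ for all other states.

Such a vector $y$ defines a random structured solution. Going down the tree, each cell independently picks one of the moves that have its current state, with probability proportional to $y$. By induction, the move $\alpha$ is picked with probability $y(\alpha)$. We write $\Pr_y$ for this distribution.

The history of $Z$ determines both $\eta_Y$ and $\ell(Y,Z)$. Hence $\Pr_y[\eta_Y=\eta,\ \ell(Y,Z)\le b]$ is a sum of variables $y$ at the first cell of $Z$, and it may appear in a linear constraint.

There are two further kinds of variables.
\begin{itemize}
\item A variable $z(i,\alpha)\ge0$ for each buyer $i$ and each move $\alpha$ of her cell with $\pi_i(\alpha)\le2b_i$.
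\item A variable $e(\alpha,Z,b)\in[0,y(\alpha)]$ for each move $\alpha$, each budget $b$, and each strand $Z$ in the subtree of a strand attached to the cell of $\alpha$.
\end{itemize}
We maximize $\sum\pi_i(\alpha)z(i,\alpha)$ subject to
\begin{align}
z(i,\alpha)&\le e(\alpha,Z,b)&&\text{if $Z$ is on a leg of $i$ and $b\ge b_i$,}\label{eq:lp1}\\
\sum_{\alpha\text{ inducing }\eta_Y=\eta}e(\alpha,Z,b)&\le{\Pr}_y[\eta_Y=\eta,\ \ell(Y,Z)\le b]&&\text{for all $Y,\eta,b$ and $Z$ in the subtree of $Y$.}\label{eq:lp2}
\end{align}
In~\eqref{eq:lp2}, $Y$ is not the root, and $\alpha$ ranges over moves of the cell to which $Y$ is attached.

Every structured solution gives a feasible point. Let $y$ indicate its moves, let $z$ indicate the buyers counted in its value, and let $e(\alpha,Z,b)=1$ exactly when $\alpha$ is used and $\ell(Y,Z)\le b$. So the optimum $\mathrm{LP}$ is at least the value of any structured solution.

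\subsubsection{Rounding}

Put $\rho=\lfloor K^{1/11}\rfloor$ and
\[
(r_1,r_2,r_3,r_4)=(\rho^7,\rho^3,\rho,1),\qquad\Delta_1=1,\qquad\Delta_{j+1}=r_j\Delta_j .
\]
Then $\Delta_4\le K$, and $r_j/r_{j+1}^2=\rho$ for $j=1,2,3$. We round an optimal point as follows.
\begin{enumerate}
\item Choose $j\in\{1,2,3\}$ and $d_0\in\{-K,\dots,K-1\}$ uniformly. The depths $d_0+a\Delta_j$ with $0\le a<r_j$, and the strands at these depths, are \term{active}.
\item Sample a structured solution from $\Pr_y$. Each cell also draws an independent uniform number $U\in[0,1)$.
\item Consider each active strand $Q$ and each strand $Z$ that is $\Delta_j$ generations below it. Let $Y$ be the child of $Q$ towards $Z$, and let $\eta$ be its sampled history. Let $\alpha$ and $U$ be the choices of the cell to which $Y$ is attached. Let $b^*$ be the largest budget with
\[
{\Pr}_y[\ell(Y,Z)\le b^*\mid\eta_Y=\eta]\le\frac1{2r_j}.
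\]
If $b^*$ exists and $e(\alpha,Z,b^*)>Uy(\alpha)$, then \term{erase} $Z$.
\item Zero all inactive strands and all strands in the subtrees of erased strands.
\end{enumerate}
Histories and the numbers $\ell(Y,Z)$ always refer to the sample from step~2.

Fix a buyer $i$ and a move $\alpha$ with $z(i,\alpha)>0$. For a leg $Z_1,\dots,Z_t$ of hers, let $\eta$ be the history that $\alpha$ induces at $Z_1$, and put
\[
X(d)={\Pr}_y\bigl[\ell(Z_1,Z_{\min(d,t)})\le b_i\bigm|\eta_{Z_1}=\eta\bigr].
\]
The function $X$ is nonincreasing. Call the leg \term{unlikely} for $j$ if $X(\Delta_j)\le1/(2r_j)$, and \term{likely} for $j$ if $X(\Delta_{j+1})\ge1/(2r_{j+1})$.

A leg that is not likely for $j$ is unlikely for every larger index. Thus each leg is neither likely nor unlikely for at most one $j$. As there are two legs and three indices, for some $j$ both legs are likely or unlikely. Condition on this $j$ and on a value of $d_0$ that makes the top strand $Q$ of buyer $i$ active. These conditions hold with probability $r_j/(6K)$.

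\textbf{Making both legs affordable:}
Let $\mathcal E$ be the event that the cell of buyer $i$ picks $\alpha$, that its number $U$ is less than $z(i,\alpha)/y(\alpha)$, and that $\ell(Z_1,Z_{\min(\Delta_{j+1},t)})\le b_i$ for each of her likely legs. Given $\alpha$, the number $U$ and the choices in the two subtrees containing her legs are independent. Therefore
\[
\Pr[\mathcal E]\ge\frac{z(i,\alpha)}{4r_{j+1}^2}.
\]
Suppose that $\mathcal E$ occurs. On a likely leg, every active strand has index at most $(r_j-1)\Delta_j<\Delta_{j+1}$. Such a leg costs at most $2b_i$ after step~4.

On an unlikely leg, the strands before $Z_{\Delta_j}$ are inactive. If $Z_{\Delta_j}$ exists, then $b^*\ge b_i$ in step~3, and~\eqref{eq:lp1} shows that it is erased. Such a leg is free.

\textbf{Keeping the top strand:}
Fewer than $r_j$ strands among $Q$ and its ancestors are considered for erasure. Let $Z$ be one of them, and let $Y$ be as in step~3. The event $\mathcal E$ fixes the history $\eta$ of $Y$, and apart from this it depends only on choices made in the subtree of $Y$. Given $\eta_Y=\eta$, these choices are independent of the move and the number $U$ that decide about $Z$. If $b^*$ does not exist, $Z$ is not erased. Otherwise~\eqref{eq:lp2} gives
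\[
\Pr[Z\text{ is erased}\mid\mathcal E]
=\frac{\sum_{\alpha'\text{ inducing }\eta_Y=\eta}e(\alpha',Z,b^*)}{\Pr_y[\eta_Y=\eta]}\le\frac1{2r_j}.
\]
So, given $\mathcal E$, the strand $Q$ keeps its heights with probability at least $1/2$.

In that case the cost for buyer $i$ lies between $\pi_i(\alpha)$ and $6b_i$. Altogether, this happens with probability at least
\[
\frac{r_j}{6K}\cdot\frac{z(i,\alpha)}{4r_{j+1}^2}\cdot\frac12=\frac{\rho\,z(i,\alpha)}{48K}.
\]
For a fixed buyer, different moves give disjoint events. Summing over buyers and moves, and applying Remark~\ref{rem:scale}, we obtain expected revenue at least $\rho\cdot\mathrm{LP}/(288K)$. Appendix~\ref{app:derand} removes the randomness, which completes the proof of Lemma~\ref{lem:global}.

\subsection{Summing up}

Lemma~\ref{lem:far} approximates $\IN_{\rm far}$ within a factor of $O((\log m)^{0.96})$. By trying all schemes, Lemmas~\ref{lem:structured} and~\ref{lem:global} approximate $\IN_{\rm near}$ within a factor of $O(DgK^{10/11})$, which is also $O((\log m)^{0.96})$. Flattening loses a further factor $k'$. Hence we approximate $\IN$ within
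\[
O\bigl((\log m)^{0.98}\log\log m\bigr)=o\bigl(\log m/(\log\log m)^2\bigr).
\]
Lemma~\ref{lem:legs} approximates $\LEG$ within $O(\log m/(\log\log m)^2)$. Since $\IN+\LEG=\Omega(\OPT)$, the best solution found, converted by Lemma~\ref{lem:strands}, proves Theorem~\ref{thm:main}.

\section{Hardness on trees}\label{sec:hard}

This section is independent of the previous ones and has its own notation. A \term{Label Cover} instance is a biregular bipartite graph $(A,B,E)$ with alphabets $\Sigma_A,\Sigma_B$ and a map $\pr_e:\Sigma_A\to\Sigma_B$ for each edge. A labeling of the vertices satisfies $e=(v,w)$ if $\pr_e$ sends the label of $v$ to the label of $w$. The value of the instance is the largest fraction of edges satisfied by one labeling.

\begin{theorem}[\cite{ALMSS,Raz}; see~\cite{Feige} for the regular form]\label{thm:lc}
For $0<\delta<1/2$, a 3SAT instance of size $N$ can be transformed in time $N^{O(\log(1/\delta))}$ into a Label Cover instance with alphabets of size $(1/\delta)^{O(1)}$. Its value is $1$ if the formula is satisfiable, and at most $\delta$ otherwise.
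\end{theorem}

We use the conjecture of Moshkovitz~\cite{Moshkovitz} in the following biregular form.

\begin{conjecture}[Projection Games Conjecture]
There is $c>0$ such that, for all $\delta\ge N^{-c}$, the transformation in Theorem~\ref{thm:lc} can be done in time $N^{O(1)}$.
\end{conjecture}

\subsection{The construction}

Let $K\ge4$ be an integer and let $\delta=K^{-3}$. Identify $\Sigma_A$ with $\mathbb Z_a$. By adding unused labels, assume that $|\Sigma_B|\ge K$. Put $T=\lfloor|\Sigma_B|/K\rfloor$. Choose a prime $q$ between $|B||\Sigma_B|$ and $2|B||\Sigma_B|$, and view $B\times\Sigma_B$ as a subset of $\mathbb F_q$.

\textbf{The tree:}
Take a complete tree of depth $K$ in which the children of every internal vertex are indexed by the tuples $(v,\tau,\xi,\zeta)\in A\times\mathbb Z_a\times\mathbb F_q^2$. Let $R=|A|aq^2$ be their number. For $1\le t\le T$, the $t$-th \term{key} of a child is $\xi+t\zeta$. The keys of a uniformly random child are uniform and pairwise independent. The edge above a vertex of depth $k$ has \term{level} $k$.

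\textbf{The buyers:}
For $1\le k\le K$ and $0\le j<a$, let $b(k,j)=K^{(k-1)a+j+1}$. Consider the following sequence of uniform choices:
\begin{enumerate}
\item a vertex $x$ of depth $k-1$ and a child $c=(v,\tau,\xi,\zeta)$ of $x$;
\item an edge $e=(v,w)\in E$ at $v$ and an index $t\le T$;
\item a child $c'$ of $x$ whose $t$-th key is $(w,\pr_e(j+\tau))$;
\item a leaf $z$ in the subtree of $c'$.
\end{enumerate}
The outcomes are equally likely, and their number $W$ does not depend on $k$ or $j$. For each outcome with $c'\ne c$, create $K^{Ka}/b(k,j)$ buyers with endpoints $c,z$ and budget $b(k,j)$.

We measure revenue in units of $WK^{Ka}$. If $d$ denotes the cost of the $c$-$z$ path, the revenue is then
\begin{equation}\label{eq:norm}
\sum_{k,j}\E\Bigl[\frac{d}{b(k,j)}\,\mathbf 1\{d\le b(k,j),\ c'\ne c\}\Bigr].
\end{equation}

\subsection{Completeness}

\begin{lemma}\label{lem:yes}
If the value is $1$, some prices have revenue at least $K/4$.
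\end{lemma}

\begin{proof}
Fix a labeling $L$ that satisfies all edges. Call a child \term{clear} if one of its keys has the form $(w,L(w))$. At most a fraction $T|B|/q\le1/K$ of the children of any vertex are clear.

Consider a vertex $c=(v,\tau,\xi,\zeta)$ of depth $k$. If $c$ or one of its ancestors is clear, the edge above $c$ is free. Otherwise it has price $b(k,j)$, where $j+\tau=L(v)$. The second case covers a fraction at least $(1-1/K)^k\ge1/4$ of the vertices of depth $k$.

For such $c$ and this $j$, the child $c'$ is always clear. So $c'\ne c$, and the path costs exactly $b(k,j)$. Each level therefore contributes at least $1/4$ to~\eqref{eq:norm}.
\end{proof}

\subsection{Soundness}

Assume now that the value is at most $\delta$. First we show that no choice of labels can concentrate the buyers on a small set of children $c'$.

\begin{lemma}\label{lem:spread}
Let $v\in A$, $\sigma\in\Sigma_A$ and $\chi\in\{0,1\}$ have any joint distribution in which $v$ is uniform. Choose $e=(v,w)$ and $t$ uniformly, and then a uniform child index $c'$ whose $t$-th key is $(w,\pr_e(\sigma))$. Put $\psi(c'')=R\cdot\Pr[\chi=1,\ c'=c'']$. Then, for a uniform index $c''$,
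\[
\E\bigl|\psi(c'')-\Pr[\chi=1]\bigr|\le2/K .
\]
\end{lemma}

\begin{proof}
For $y\in\mathbb F_q$, put $\varrho(y)=q\Pr[\chi=1,\ (w,\pr_e(\sigma))=y]$. The mean of $\varrho$ is $\Pr[\chi=1]$, and $\psi(c'')$ is the average of $\varrho$ over the $T$ keys of $c''$. By pairwise independence, the variance of $\psi$ is at most $\E_y[\varrho(y)^2]/T$.

By biregularity, $e$ and $w$ are uniform. Thus
\[
\E_y[\varrho(y)^2]\le\frac q{|B|}\,\E_w\sum_{\theta\in\Sigma_B}\Pr[\pr_e(\sigma)=\theta\mid w]^2
\le2|\Sigma_B|\;\E_w\max_\theta\Pr[\pr_e(\sigma)=\theta\mid w].
\]
The last expectation is at most $\delta$. Indeed, it is the expected fraction of satisfied edges when each $v$ draws its label from the law of $\sigma$ given $v$, and each $w$ takes the maximizing $\theta$. Since $T\ge|\Sigma_B|/(2K)$, the variance is at most $4K\delta=4/K^2$.
\end{proof}

\begin{lemma}\label{lem:no}
All prices have revenue at most $2\log K+11$.
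\end{lemma}

\begin{proof}
Let $p(c)$ be the price of the edge above $c$. Let $\lambda_k(z)$ be the cost of the path to the leaf $z$ from its ancestor of depth $k-1$. If $c'\ne c$, then $d=p(c)+\lambda_k(z)$. We bound the contributions of these two terms to~\eqref{eq:norm} separately. Including the outcomes with $c'=c$ only increases our bounds.

\textbf{The path to the leaf:}
Put
\[
\Gamma_k(z)=\sum_j\frac{\lambda_k(z)}{b(k,j)}\,\mathbf 1\{\lambda_k(z)\le b(k,j)\}.
\]
As $(k,j)$ advances lexicographically, $\lambda_k(z)$ does not increase and the budget grows by a factor of $K$. Hence $\sum_k\Gamma_k(z)\le2$ for every leaf $z$.

For every $j$, the label $j+\tau$ is uniform given $v$. So the law of $c'$ does not depend on $j$, and Lemma~\ref{lem:spread} applies to it with $\chi=1$. The contribution of $\lambda_k(z)$, summed over all levels, is therefore at most
\[
\sum_k\Bigl(\E_z\Gamma_k(z)+2\cdot\frac2K\Bigr)\le6,
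\]
where $z$ is now a uniform leaf.

\textbf{The edge above $c$:}
Call an edge of level $k$ \term{active} if its price exceeds $K^{(k-1)a}=b(k,0)/K$. No buyer of a smaller level can afford such an edge. Let $j(c)$ be the least $j$ with $p(c)\le b(k,j)$, or $0$ if there is none.

Sum the ratios $p(c)/b(k,j)$ that are at most $1$ over all $j$, leaving out $j(c)$ when the edge is active. The sum is at most $2/K$. Over all levels, these terms contribute at most $2$.

It remains to consider an active edge above $c$ with $j=j(c)$. Such a buyer pays only if the $c'$-$z$ path has no active edge. For a vertex $y$, let $\varphi(y)$ be the fraction of leaves in its subtree that are reached from $y$ without using an active edge. For an internal vertex $x$, let $\bar a_x$ be the fraction of active edges to its children, and let $\bar\varphi_x$ be the mean of $\varphi$ over its children.

Apply Lemma~\ref{lem:spread} to a uniform child $c$ of $x$, with $\sigma=j(c)+\tau$ and with $\chi$ indicating that the edge above $c$ is active. Given $x$, the remaining terms contribute at most $\bar a_x\bar\varphi_x+2/K$. The total revenue is thus at most
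\begin{equation}\label{eq:pot}
10+\sum_{k=1}^K\E_{x\text{ of depth }k-1}[\bar a_x\bar\varphi_x].
\end{equation}

\textbf{The potential:}
Put $\epsilon=1/\log K$. We have $\varphi(x)=\E_c[(1-\chi)\varphi(c)]$. H\"older's inequality gives
\[
\varphi(x)^{1+\epsilon}\le(1-\bar a_x)^\epsilon\,\E_c[\varphi(c)^{1+\epsilon}]\le(1-\epsilon\bar a_x)\,\E_c[\varphi(c)^{1+\epsilon}].
\]
By Jensen's inequality, it follows that
\[
\epsilon\,\bar a_x\bar\varphi_x^{\,1+\epsilon}\le\E_c[\varphi(c)^{1+\epsilon}]-\varphi(x)^{1+\epsilon}.
\]
Average this over each depth and sum over the depths. The right-hand side telescopes to at most $1$. Finally, $\bar\varphi_x\le2\bar\varphi_x^{\,1+\epsilon}+1/K$, because $\bar\varphi_x^{\,\epsilon}\ge1/2$ whenever $\bar\varphi_x\ge1/K$. So the sum in~\eqref{eq:pot} is at most $2\log K+1$.
\end{proof}

\subsection{Choosing the parameters}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
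Lemmas~\ref{lem:yes} and~\ref{lem:no} give a gap of $\Omega(K/\log K)$. The construction satisfies
\[
\log m=\Theta(K\log R),\qquad\log n=O(K\log R+\log|E|+Ka\log K),
\]
and it takes time polynomial in its size. For constant $K$ this size is polynomial in $N$, which proves item~1.

For item~2, take $K=\lceil N^\gamma\rceil$ with a small constant $\gamma>0$. Theorem~\ref{thm:lc} gives $a=K^{O(1)}$ with an absolute exponent. It also bounds $\log R$ and $\log|E|$ by $O_\gamma(\log^2K)$. For large $N$, the instance therefore has size $2^{K^{O(1)}}=2^{N^{O(\gamma)}}$, and $\log\log m=\Theta(\log K)$. The gap is
\[
\Omega\Bigl(\frac{\log m}{\log R\cdot\log K}\Bigr)=\Omega_\gamma\Bigl(\frac{\log m}{(\log\log m)^3}\Bigr).
\]
A polynomial time algorithm with an asymptotically smaller ratio would decide 3SAT in time $2^{N^{O(\gamma)}}$. For small enough $\gamma$, this contradicts the assumption.

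For item~3, choose $\gamma$ so small that also $K^{-3}\ge N^{-c}$ for large $N$. The conjecture gives $\log R=O_\gamma(\log K)$, and the gap becomes $\Omega_\gamma(\log m/(\log\log m)^2)$.
\end{proof}

\section{Concluding remarks}

We have improved the approximation ratio for trees and cactus graphs to $O(\log m/(\log\log m)^2)$ and proved a conditional matching lower bound. Without the Projection Games Conjecture, a factor of $\log\log m$ separates our two bounds. It comes entirely from the size of the instances in Theorem~\ref{thm:lc}, and we have not been able to remove it. We have made no attempt to reduce the degree of the running time, which is large.

Turko and Byrka~\cite{TB} ask whether a sublogarithmic ratio is possible on all graphs of bounded treewidth. We leave this question open. Theorem~\ref{thm:hard} limits how far below $\log m$ such a ratio could be.

\appendix
\section{Omitted proofs and technical details}

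\subsection{The tree of strands}\label{app:strands}

Here we prove Lemma~\ref{lem:strands}.

\subsubsection{Rounding the prices}

Rescale the budgets so that the largest is $4mn$. Charging this amount on every edge at one endpoint of a richest buyer shows that $\OPT\ge4mn$. Discard the buyers with $b_i<2m$, who together pay at most $\OPT/2$.

Take optimal prices and cap them at $4mn$, which does not change the cost for any served buyer. Then round each price up to a positive even integer. This adds at most $2m$ to any distance. Call the resulting metric $d$. The remaining buyers that were served satisfy $d(u_i,v_i)\le2b_i$, and their distances sum to at least $\OPT/2$. The sum of all prices is at most $H$. In the strand instances, buyer $i$ gets the budget $\lfloor4b_i\rfloor$.

\subsubsection{Building the strands}

Root $G$ at any vertex. Each biconnected component $C$ is an edge or a cycle, and it has a topmost vertex $r_C$. Let $m(C)$ count the edges in $C$ and in all components below it. Let $m(v)$ be the sum of $m(C)$ over the components with $r_C=v$.

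Let $w_C$ be a vertex of $C$ other than $r_C$ with the largest $m(v)$. The successor of $C$ is a component with topmost vertex $w_C$ and the largest $m(\cdot)$, if there is one. Following successors partitions the components into \term{chains}.

Each component receives a \term{type}. An edge has the type \term{step}. A cycle has one of five types: step, or a choice of one of its two $r_C$-$w_C$ arcs together with a direction along that arc. We draw the types of the cycles uniformly and pairwise independently, using linear functions over $\mathbb F_5$. The sample space has polynomial size, and each of its points gives one instance in the list.

The root strand has only position $0$, where the root of $G$ is located. Its size is $m$. Each chain gives an open strand $Q$, with one position after $0$ for each of its step components. If $C_1$ is the first component of the chain, then $Q$ has size $m(C_1)$ and is attached at the location of $r_{C_1}$.

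Let $C$ be a component of this chain that is preceded by $j$ step components.
\begin{itemize}
\item If $C$ is a step component, $w_C$ is located at position $j+1$ of $Q$.
\item Otherwise, a closed strand is attached at position $j$ of $Q$. The interior vertices of the chosen arc are located at its positions $1,2,\dots$, in the chosen direction. Its size is the number of edges of the arc plus the sum of $m(v)$ over these vertices.
\item In both cases, the remaining vertices of $C$ other than $r_C$ are located at position $j$ of $Q$.
\end{itemize}

The sizes of the children of a strand count disjoint subsets of the edges counted by its own size. Suppose that a chain starts with a component $C'$ at a vertex $v\ne r_C$ of a component $C$. Then $m(C')\le m(C)/2$: either $v\ne w_C$, or $C'$ is not the successor of $C$. The parent and the children of a closed strand come from chains, as do the children of the root. So among four consecutive generations, at least two come from chains. This proves item~3.

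\subsubsection{From heights to prices}

Call a function $\phi_C\ge0$ on the vertices of $C$ \term{admissible} if it has the following form.
\begin{itemize}
\item For the type step, it vanishes outside $w_C$.
\item For another type, it vanishes outside the interior of the chosen arc. Along this interior, in the chosen direction, it is nondecreasing up to some vertex and zero afterwards.
\end{itemize}
Height functions correspond exactly to families of admissible functions. The values $\phi_C(w_C)$ of the step components are the increments along open strands, and the other functions are the heights of closed strands.

Give each edge $xy$ of $C$ the price $|\phi_C(x)-\phi_C(y)|$. In a cycle we can delete one edge so that $\phi_C$ is monotone along the remaining path. Hence the distance between any two vertices $x,y$ of $C$ is exactly $|\phi_C(x)-\phi_C(y)|$.

Let $u^C$ be the vertex at which paths from $u$ enter $C$. The distance between $u$ and $v$ is then
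\begin{equation}\label{eq:blocks}
\sum_C|\phi_C(u^C)-\phi_C(v^C)| .
\end{equation}
Within a chain, the components with $u^C=w_C$ form a prefix, and $\pos_Q(u)$ counts the step components in this prefix. Therefore~\eqref{eq:blocks} equals~\eqref{eq:cost}. Remark~\ref{rem:scale} now gives item~1.

\subsubsection{From prices to heights}

\begin{lemma}\label{lem:cycle}
For every cycle $C$ there is a list of $18$ integer-valued functions, each admissible for some type, such that:
\begin{enumerate}
\item the zero function is on the list;
\item $\phi(x)\le d(r_C,x)$ for every listed $\phi$ and every vertex $x$;
\item for any vertices $x,y$, some listed $\phi$ has $d(x,y)/2\le|\phi(x)-\phi(y)|\le2d(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
View $C$ as a circle, and write $r=r_C$. Mark $r$, $w_C$ and the point opposite to $r$. The marks and the open arcs between consecutive marks divide the circle into at most six pieces. For a piece $I$ and a mark $o$, define
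\[
\phi_{I,o}(x)=\begin{cases}d(x,o)&\text{if }x\in I\text{ and }d(x,o)\le d(x,r),\\0&\text{otherwise.}\end{cases}
\]
Pad the list with zero functions if necessary. The values are integers, because all prices are even. Item~2 is immediate, and $I=\{r\}$ gives item~1.

The piece $\{w_C\}$ gives functions of the type step. Any other piece except $\{r\}$ lies in the interior of one $r$-$w_C$ arc. If $I$ is a single point, admissibility is clear. If $I$ is an open arc, it has at most half the length of the circle. The condition $d(x,o)\le d(x,r)$ defines a half-circle or the whole circle, so it selects a connected subset of $I$. This subset contains neither $o$ nor the point opposite to $o$. Thus $d(\cdot,o)$ is monotone on it, and $\phi_{I,o}$ is admissible for one of the two directions.

For item~3, let $\delta=d(x,y)>0$. If $x$ and $y$ lie in the same piece $I$, then $\phi_{I,r}$ gives the difference $\delta$. Otherwise assume that $d(x,r)\ge d(y,r)$, so $d(x,r)\ge\delta/2$. If $d(x,r)\le2\delta$, use $\phi_{I,r}$ for the piece $I$ containing $x$.

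In the remaining case, both vertices are at distance more than $\delta$ from $r$. A shortest $x$-$y$ arc contains a mark $o$, and one of the two vertices is at distance between $\delta/2$ and $\delta$ from $o$. Use $\phi_{I,o}$ for the piece $I$ containing that vertex.
\end{proof}

For each cycle, pick an entry of its list uniformly and independently. Let $\phi_C$ be this function if it is admissible for the type of $C$, and zero otherwise. Every listed function is then obtained with probability at least $1/90$, and these choices are pairwise independent. For an edge component, let $\phi_C(w_C)$ be its price. The resulting heights are integers not exceeding $H$.

Consider a buyer with $\delta=d(u_i,v_i)\le2b_i$, and put $\delta_C=d(u_i^C,v_i^C)$, so that $\delta=\sum_C\delta_C$. Among the components with $\delta_C>0$, there is at most one, say $C_0$, in which neither $u_i^C$ nor $v_i^C$ is the topmost vertex. Every other component contributes at most $\delta_C$ to~\eqref{eq:blocks}, and it contributes at least $\delta_C/2$ with probability at least $1/90$.

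If $C_0$ exists and $\delta_{C_0}\ge\delta/2$, then with probability at least $1/90$ the buyer's cost lies in $[\delta/4,2\delta]$. Otherwise we count only the outcomes with $\phi_{C_0}=0$, or all outcomes if $C_0$ does not exist. In these outcomes her cost is at most $\delta$. By pairwise independence, they contribute at least $\delta/(4\cdot90^2)$ to her expected cost.

In all counted outcomes, her cost is an integer not exceeding $4b_i$, so she is served. The expected revenue is therefore $\Omega(\OPT)$, which proves item~2 of Lemma~\ref{lem:strands}. \qed

\subsection{Approximating staircases}\label{app:stairs}

\begin{proof}[Proof of Lemma~\ref{lem:stairs}]
We construct $f^-$. Reversing the order of both the positions and the values gives $f^+$. If $\omega=0$, the constant staircase $0$ suffices, so assume that $\omega>0$. Number the positions of the track $1,2,\dots$.

Let $\Phi(t,s)$ be the largest weight of a staircase on the first $t$ positions with values at most $s$. This table is computed by dynamic programming. It is nondecreasing in both arguments and bounded by $\omega$. Extending a staircase by the constant value $s$ shows that
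\begin{equation}\label{eq:phi}
\sum_{t<x\le t'}w(x,s)\le\Phi(t',s)-\Phi(t,s)\qquad\text{for }t\le t'.
\end{equation}

Put $\epsilon=\omega/(KS)$. Given $f$ and $1\le s\le S$, let $t_s$ be the number of positions with $f(x)<s$, and let $n_s=\lfloor\Phi(t_s,s)/\epsilon\rfloor$. Then $0\le n_1\le\dots\le n_S\le KS$. Let $t_s'\ge t_s$ be the largest $t$ with $\lfloor\Phi(t,s)/\epsilon\rfloor=n_s$. Define
\[
f^-(x)=\max\bigl(\{0\}\cup\{s:x>t'_s\}\bigr).
\]
This is a staircase, and $f^-\le f$. If $f(x)=s\ne f^-(x)$, then $t_s<x\le t_s'$. By~\eqref{eq:phi}, such positions have total weight at most $\epsilon$ for each $s$, and at most $\omega/K$ in all.

The staircase $f^-$ is determined by the sequence $(n_s)$. We enumerate all such sequences. Since $S=O(J/\log K)$, their number is at most
\[
\binom{KS+S}{S}\le(3K+3)^S=2^{O(J)}.\qedhere
\]
\end{proof}

\subsection{Structured solutions}\label{app:structured}

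\begin{proof}[Proof of Lemma~\ref{lem:structured}]
Assign a kind to each near buyer who is served by $h^*$ and has positive inner cost. Let $\tau_i$ be the difference in $h^*$ between her tip and her pivot, where the pivot for kind (a) is $0$. Then $\pi_i(h^*)/2\le\tau_i\le b_i$, and $\tau_i$ is an integer in $[1,H]$.

Round $\tau_i$ to a power of two $\hat\tau_i$, downwards for kinds (a) and (b) and upwards for kind (c). Then $\pi_i(h^*)/4\le\hat\tau_i\le2b_i$. A scheme \term{catches} the buyer if it has her kind, it has her level (unless the kind is (a)), and $\hat\tau_i$ is one of its scales. Every such buyer is caught by some scheme. Fix a scheme for which the sum $A$ of $\hat\tau_i$ over the caught buyers is $\Omega(\IN_{\rm near}/(Dg))$.

On a closed strand, give the break of $h^*$ to the cell containing it, and give $\beta=\infty$ to the earlier cells. The later cells are irrelevant and will be ignored. On an open strand, give $\beta=\infty$ to all cells. Every caught buyer is now compatible. Let $W$ be the sum of $\omega$ over all cells that are not ignored.

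Suppose that a cell uses a staircase $f$, and that a compatible buyer has her tip $x$ on the track. By the definition of an action, her inner cost is $\sigma_{f(x)}$ for kinds (a) and (b), and $\min(F,\sigma_{f(x)})$ for kind (c). We build two structured solutions with the breaks chosen above. Cells with an empty track use the zero function in both.

\textbf{Following $h^*$:}
In each cell, define a staircase $f$ by rounding $|h^*(x)-h^*(\mu)|$ to a scale, downwards for kinds (a) and (b) and upwards for kind (c). A caught buyer with tip $x$ has $\sigma_{f(x)}=\hat\tau_i$. For kinds (a) and (b), use $f^-$. For kind (c), use $f^+$ and $F=h^*(\mu)-h^*(l)$, which is at most $\sigma_{f^+(l)}$.

In every case, $\rise(x)\le h^*(x)-h^*(l)$ for all positions $x$ up to the break. By induction along each strand, no height exceeds its value in $h^*$. So each leg of a caught buyer costs at most $b_i$.

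If the staircase used agrees with $f$ at her tip, her inner cost lies in $[\hat\tau_i/2,\hat\tau_i]$. For kind (c), this uses $F\ge\tau_i\ge\hat\tau_i/2$. By Lemma~\ref{lem:stairs}, the other caught buyers account for at most $W/K$ of the sum $A$. The value is thus at least $(A-W/K)/2$.

\textbf{Using one depth:}
The cells of the strands at some depth have total $\omega$ at least $W/K$. In each of them, take a staircase of weight $\omega$ and replace it by its approximation $f\in\mathcal F$, which has weight at least $(1-1/K)\omega$. For kind (c), put $F=\sigma_{f(l)}$. Use the zero function at all other depths. The buyers of these cells have free legs, so the value is at least $W/(2K)$.

One of the two values is at least $A/4$.
\end{proof}

\subsection{Derandomizing the global price assignment}\label{app:derand}

We try all values of $j$ and $d_0$. Call a buyer \term{certified} if her top strand is active and is not in the subtree of an erased strand, her inner cost is at most $2b_i$, and on each of her legs the rounded heights that remain after step~4 sum to at most $b_i$. A certified buyer has cost at most $6b_i$. The analysis of the rounding shows that the expected total inner cost of the certified buyers is at least $\rho\cdot\mathrm{LP}/(48K)$.

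The number $U$ of a cell matters only through comparisons with the ratios $e(\alpha,Z,b)/y(\alpha)$. Hence each cell has polynomially many relevant outcomes $(\alpha,U)$. We fix these outcomes one cell at a time, from the root down, never decreasing the conditional expectation.

It remains to compute this expectation. Whether buyer $i$ is certified depends only on the cells of three paths: from the root to her cell, and from her cell to her two leaves. Along each path, extend the state by the smallest depth at which a strand of that path has been ordered to be erased. The extended states form a Markov chain with polynomially many states, also after some outcomes have been fixed.

The extended state and the outcome at her cell determine her inner cost and whether her top strand is kept. Given these, the two lower chains are independent, and their final states determine the remaining rounded costs of her legs. Multiplying the transition matrices along the three paths gives her expected contribution in polynomial time. \qed

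\end{document}
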